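\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}
\title{High Order Random Walks Beyond Worst-Case Links:\\
The Computational Threshold of the Potts Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Glauber dynamics of a spin system is a high order random walk. For
antiferromagnetic systems with two spins, it is known to mix rapidly on every
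graph up to the tree uniqueness threshold, beyond which approximate counting is
hard. For a fixed number $q\geq 3$ of spins, the known methods either exclude
short cycles or miss the threshold by a constant factor.

We show that the walk is governed by the \emph{self-consistent} links, in which
the spins around a site agree on average with their own conditional laws. The
other links may expand badly. This gives two Spectral Gap Theorems, with no
assumption on girth.

The first concerns the $q$-state antiferromagnetic Potts model with edge weight
$\beta$. On every $n$-vertex graph of maximum degree $\Delta$, the walk has
spectral gap $\Omega(1/n)$ whenever
\[
q\geq(1-\beta)\Delta+Cq^2/\Delta,
\]
where $C$ is an absolute constant. For even $q<(1-\beta)\Delta$, approximate
counting is hard by a theorem of Galanis, \v{S}tefankovi\v{c} and Vigoda. The
computational threshold is thus located up to an additive error that tends to
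zero as the degree grows.

The second concerns arbitrary spin systems with interactions of order
$1/\Delta$. In the interior of the limiting uniqueness region, the walk has gap
$\Omega(1/n)$ on every regular graph of large degree, and we determine this gap
asymptotically. For the ferromagnetic Potts model we obtain the asymptotically
sharp mixing threshold on all graphs of large maximum degree.
\end{abstract}

\section{Introduction}

Kaufman and Oppenheim \cite{KO} proved that one-sided expansion of the links of
a simplicial complex gives optimal mixing of its high order random walks. Their
theorem and its refinement by Alev and Lau \cite{AL} changed the analysis of
Markov chains. They led to the sampling of matroid bases \cite{ALOV}. They also
led to rapid mixing for antiferromagnetic two-spin systems throughout the tree
uniqueness region \cite{ALO,CLV,CFYZ}, which is where these systems are
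tractable \cite{Wei,Sly10}.

The natural next goal is the same picture for more than two spins. The two-spin
proofs bound the expansion of links through Weitz's reduction from graphs to
trees \cite{Wei}. No such reduction holds for general spin systems
\cite{Sly08}. One can instead try to deduce everything from the links of
codimension two \cite{Opp,LO}, but the worst of these links are too poor to
reach the threshold.

In this paper we show that the worst links can be disregarded. Garland's
localization leaves over a nonnegative second order term. This term prevents the
gradient of a slowly decaying cochain from concentrating on links that are out
of local equilibrium.

\subsection{On spin systems and their complexes}

Let $G=(V,E)$ be a graph with $n$ vertices, called \emph{sites}, and maximum
degree at most $\Delta$. A probability measure $\mu$ on $[q]^V$ is a weight on
the top faces of the complex of partial assignments. Passing to a link means
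pinning some of the spins. The lower random walk on top faces picks a uniform
site and resamples its spin, so it is the Glauber dynamics. We write its spectral
gap as $\gamma(\mu)/n$.

\begin{definition}[Antiferromagnetic Potts model]
For $q\geq3$ and $0<\beta<1$, this is the measure $\mu(x)=\beta^{m(x)}/Z$ on
$[q]^V$, where $m(x)$ is the number of monochromatic edges. The normalizing
constant $Z$ is the \emph{partition function}.
\end{definition}

\subsection{On mixing thresholds and related results}

The Potts model is the basic test case beyond two spins. Its critical point on
the $\Delta$-regular tree is $(1-\beta)\Delta=q$; see \cite{BBBR} for a proof
when $\Delta$ is large. One side of the computational picture has been known for
over a decade.

\begin{theorem}[Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV}]
\label{hardness}
Let $q\geq4$ be even and $(1-\beta)\Delta>q$. Unless $\mathrm{NP}=\mathrm{RP}$,
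there is no FPRAS for $Z$ on $\Delta$-regular graphs.
\end{theorem}

On the other side, nearly optimal spatial mixing is known on trees, with
algorithmic consequences at large girth \cite{CLMM,BBR}. Chen and Liu \cite{CL1}
recently treated colorings and other multi-spin systems at girth five, and
Schiller \cite{Sch} treated sparse random graphs. On general graphs, the
published bounds lose a constant factor. For proper colorings ($\beta=0$) the
factor was lowered to $1.7408$ by Li and Oveis Gharan \cite{LiO} and to $1+1/e$
by Yang \cite{Yan}. To our knowledge, for no fixed $q\geq3$ was there an
algorithm that works on all graphs within a factor $1+o(1)$ of the threshold.

For the ferromagnetic Potts model on general graphs, the mixing threshold is
known asymptotically when $q$ is large compared with $\Delta$ \cite{BGP}. For
fixed $q$ it is known on the complete graph \cite{Cuff}.

\subsection{Spectral gap theorems and their implications}

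\begin{theorem}[Spectral Gap Theorem for the Potts model; see
Theorem~\ref{potts} and Corollary~\ref{potts cor}]\label{intro potts}
There is an absolute constant $C_0$ such that, for all $q$, $\beta$ and $\Delta$,
on every graph of maximum degree at most $\Delta$ and under every pinning, the
antiferromagnetic Potts model satisfies
\[
\gamma\geq\frac12\left(1-\frac{(1-\beta)\Delta}{q}\right)-C_0(1-\beta).
\]
In particular, fix $q,\beta,\Delta$ with
$q\geq(1-\beta)\Delta+4C_0q^2/\Delta$. Then the walk mixes in $O(n\log n)$ steps
and $Z$ has an FPRAS.
\end{theorem}

For even $q$, Theorems~\ref{hardness} and~\ref{intro potts} place the
computational transition at
\[
\beta=1-\frac q\Delta+O\!\left(\frac{q^2}{\Delta^2}\right).
\]
Once $\Delta\geq4C_0q^2$, the condition $q\geq(1-\beta)\Delta+1$ suffices. This
is the Potts counterpart of the conjecture that $\Delta+1$ colors suffice for
sampling proper colorings. Since $C_0$ does not depend on $q$, the theorem
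reaches the threshold up to a factor $1+o(1)$ whenever $q=o(\Delta)$.

Our second theorem allows any interaction. Fix $q\geq2$, a vector $h\in\R^q$ and
a symmetric $q\times q$ matrix $J$, and let
\begin{equation}\label{scaled}
\mu(x)\propto\exp\Big(\sum_{v\in V}h(x_v)+\frac1\Delta\sum_{\{u,v\}\in E}
J(x_u,x_v)\Big).
\end{equation}
Phase transitions on graphs of large degree occur at this scale. As
$\Delta\to\infty$, the tree recursion sends the average $p$ of the marginals of
the children to
\begin{equation}\label{recursion}
\Phi(p)_a=\frac{\exp(h(a)+(Jp)_a)}{\sum_c\exp(h(c)+(Jp)_c)}.
\end{equation}
The \emph{uniqueness region} is the set of $(h,J)$ for which this recursion
forgets all boundary conditions (Definition~\ref{unique def}).

\begin{theorem}[Spectral Gap Theorem for general spin systems, informal; see
Theorem~\ref{general} and Corollary~\ref{interior}]\label{intro general}
Let $(h,J)$ be in the uniqueness region, and let $R$ be the symmetrized
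derivative of $\Phi$ at its fixed point. Uniformly over all $\Delta$-regular
graphs, with $A$ the adjacency matrix,
\[
\gamma=1-\lambda_{\max}\big(\tfrac1\Delta A\otimes R\big)+o(1)
\qquad(\Delta\to\infty).
\]
In the interior of the uniqueness region, $\gamma$ is bounded below by a positive
constant for all large $\Delta$.
\end{theorem}

Thus the tree, which is not the extremal graph in general \cite{Sly08}, does
certify rapid mixing for every system \eqref{scaled} once the degree is large.
For the ferromagnetic Potts model, where $h=0$ and $J=BI$, regularity is not
needed. Corollary~\ref{ferro} gives gap $\Omega(1/n)$ on all graphs of large
maximum degree when $B$ is below
\begin{equation}\label{Bu}
B_u(q)=\inf_{\ell>0}\frac{\ell\,(e^\ell+q-1)}{e^\ell-1}.
\end{equation}
This constant is best possible: for $B>B_u(q)$ the walk is exponentially slow on
the complete graph \cite{Cuff}.

\paragraph{On what remains open.}
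Theorem~\ref{intro potts} leaves a window of width $O(q^2/\Delta)$ in the
parameter $(1-\beta)\Delta$. It gives nothing when $\beta$ is close to $0$, so it
does not apply to proper colorings. Theorem~\ref{hardness} covers only even $q$.

\subsection{On self-consistent links, Garland's method and our work}

Put $\kappa=(1-\beta)\Delta/q$, with $q$ large and $\Delta$ much larger. Pin
every site except the two ends of an edge, so that their neighbors avoid two
colors and use the others equally often. The resulting link has second eigenvalue
about $\kappa e^\kappa/\Delta$. An argument that charges each of the $\Delta$
edges at a site for its worst link therefore stops at $\kappa e^\kappa=1$, that
is, at $\kappa\approx0.567$.

In such a link, a color is likely at $v$ because it is absent around $v$. To do
harm, the color must also be likely at the neighbors of $v$. It is then absent
although it is expected to be present. The difference between its actual and its
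expected count is exactly the Laplacian of the count. One integration by parts
moves this Laplacian onto the gradient of the cochain, where it is paid for by
the second order term.

The expansion of the square of the Laplacian that we start from is the Bochner
method of \cite{BCDP}. Its relation to Garland's method and trickle-down is
explained in \cite{GJ,CL2}. The second order terms have been exploited for
colorings in \cite{CL1,LiO}, which are the works closest to ours in technique.
Writing the defect in a mean-field equation as a Laplacian goes back to
Chatterjee \cite{Cha}. Local equilibrium has long been used in coupling
arguments, starting with \cite{DF}. The Cauchy--Schwarz step in
Theorem~\ref{potts}, combined with $se^{-s}\leq1/e$, is modeled on the
square-root potentials used for recursions in \cite{CLMM,MP}. What we add is the
weighted integration by parts (Lemmas~\ref{potts lemma} and~\ref{hardy}) and its
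combination with localization, which makes these tree calculations valid on
every graph.

\subsection{Organisation}

Section~\ref{sec complexes} sets up the complexes, and Section~\ref{sec walk} the
walk and the gradient of a cochain. Section~\ref{sec links} gives the
localization inequality; the underlying computation on two sites is in the
appendix. Section~\ref{sec main} proves the two Spectral Gap Theorems and their
corollaries.

\section{Weighted complexes of spin systems}\label{sec complexes}

A \emph{spin system} on $G$ is a probability measure on $[q]^V$ of the form
\[
\mu(x)\propto\exp\Big(\sum_vh_v(x_v)+\sum_{\{u,v\}\in E}J_{uv}(x_u,x_v)\Big),
\]
with $h_v\in\R^q$ and real matrices $J_{uv}=J_{vu}^{T}$. We set $J_{uv}=0$ unless
$u\sim v$. Its complex $X$ has vertex set $V\times[q]$, and its faces are the
partial assignments. Top faces are weighted by $\mu$. The link of a face is the
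complex of the conditional measure. That measure is a spin system on the unpinned
sites, with the same $J_{uv}$ and new fields.

A \emph{cochain} is a function $f:[q]^V\to\R$. The symbols $\E$,
$\langle\cdot,\cdot\rangle$ and $\Vert\cdot\Vert$ refer to $L^2(\mu)$. For vectors
we write $\xi\cdot\zeta$ and $|\xi|$ for the Euclidean product and norm, and we
take square roots entrywise. For a vector-valued function,
$\Vert\varphi\Vert^2=\E|\varphi|^2$. Matrices carry the operator norm.

Let $\pi_v=\pi_v(x)$ be the conditional law of $x_v$ given all other spins. Its
entries are written $\pi_v^a$.

\begin{definition}
Let $0<\tau\leq b\leq1$. A spin system is \emph{$(b,\tau)$-weak} if
$|J_{uv}(a,c)|\leq b$ for all $u,v,a,c$, and
\[
\sum_a\pi_u^a(x)\,|J_{uv}(a,c)|\leq\tau\qquad\text{for all }u,v,c,x.
\]
\end{definition}

One may always take $\tau=b$. The smaller value available for the Potts model
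makes our bounds uniform in $q$. Except in Section~\ref{sec general}, the letter
$C$ and the notation $O(\cdot)$ stand for absolute constants, which may change
from line to line.

\section{The lower random walk and the gradient}\label{sec walk}

\subsection{The lower random walk}

Let $P_v$ be conditional expectation given the spins outside $v$. Put
\[
D_v=I-P_v,\qquad L=\sum_vD_v,\qquad
\cE(f)=\langle f,Lf\rangle=\sum_v\Vert D_vf\Vert^2 .
\]
Both $P_v$ and $D_v$ are orthogonal projections. The lower random walk on top
faces is $M^-=\frac1n\sum_vP_v=I-L/n$. As $\mu$ has full support, the kernel of
$L$ consists of the constants. Let $\gamma$ be the least nonzero eigenvalue of
$L$. By the spectral theorem,
\begin{equation}\label{gap}
\gamma=\min_{f\text{ nonconstant}}\frac{\Vert Lf\Vert^2}{\cE(f)}.
\end{equation}
Since $M^-$ is positive semidefinite, its mixing time is
$O\big(\frac n\gamma\log\frac1{\min_x\mu(x)}\big)$.

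Given a site $w$, draw $x$ from $\mu$ and obtain $x'$ by resampling $x_w$ from
$\pi_w(x)$. The pair $(x,x')$ is exchangeable. Write $\E_w$ for expectation over
this pair, and $f'=f(x')$. Then
\begin{equation}\label{parts}
\langle f,Lg\rangle=\frac12\sum_w\E_w\big[(f-f')(g-g')\big],
\qquad \E_w(f-f')^2=2\Vert D_wf\Vert^2 .
\end{equation}

\subsection{The gradient of a cochain}

\begin{definition}
The \emph{gradient} of $f$ is the function
$\varphi=(\varphi_v)_{v\in V}$ with values in $(\R^q)^V$ given by
\[
\varphi_v^a(x)=\sqrt{\pi_v^a(x)}\,\big(f(x^{v\to a})-P_vf(x)\big),
\]
where $x^{v\to a}$ is $x$ with the spin at $v$ set to $a$. The \emph{second order
energy} of $f$ is
\[
\cH(f)=\sum_{v,a}\cE(\varphi_v^a).
\]
\end{definition}

The following are immediate from the definition:
\begin{equation}\label{gradient facts}
D_v\varphi_v=0,\qquad \varphi_v\cdot\sqrt{\pi_v}=0,\qquad
\Vert\varphi_v\Vert=\Vert D_vf\Vert,\qquad \Vert\varphi\Vert^2=\cE(f).
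\end{equation}

\section{Localization to links of codimension two}\label{sec links}

Let $K=K(x)$ be the symmetric matrix on $(\R^q)^V$ with blocks
\[
K_{uv}=\diag(\sqrt{\pi_u})\,J_{uv}\,\diag(\sqrt{\pi_v}).
\]
To first order, $K_{uv}(x)$ describes the correlation in the link where all sites
except $u,v$ are pinned according to $x$. We keep its dependence on $x$ instead
of passing to the worst case.

For $u\neq v$, let $r_{uv}$ be the orthogonal projection of $f$ onto
$\ker P_u\cap\ker P_v$, and put
\[
\epsilon_{uv}=\one[u\sim v]\;b\tau\big(\Vert D_uf\Vert^2+\Vert D_vf\Vert^2\big).
\]

\begin{proposition}\label{two sites}
In a $(b,\tau)$-weak system, for every cochain $f$ and all $u\neq v$,
\begin{enumerate}
\item $\Vert D_v\varphi_u\Vert^2\leq2\Vert r_{uv}\Vert^2+C\epsilon_{uv}$;
\item $\big|\langle D_uf,D_vf\rangle+\E[\varphi_u\cdot K_{uv}\varphi_v]
-\Vert r_{uv}\Vert^2\big|\leq\frac12\Vert r_{uv}\Vert^2+C\epsilon_{uv}$.
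\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{appendix}. Summing over pairs of sites gives
the inequality on which both main theorems rest.

\begin{proposition}[Localization]\label{localization}
In a $(b,\tau)$-weak system, every cochain $f$ satisfies
\begin{equation}\label{lower}
\Vert Lf\Vert^2\geq(1-C\Delta b\tau)\,\cE(f)-\E[\varphi\cdot K\varphi]
+\tfrac14\cH(f).
\end{equation}
If $f=\sum_vf_v(x_v)$, then moreover $\cH(f)\leq C\Delta b\tau\,\cE(f)$ and
\begin{equation}\label{upper}
\Vert Lf\Vert^2\leq(1+C\Delta b\tau)\,\cE(f)-\E[\varphi\cdot K\varphi].
\end{equation}
\end{proposition}

\begin{proof}
All sums are over ordered pairs $u\neq v$. We have
\[
\Vert Lf\Vert^2=\cE(f)+\sum\langle D_uf,D_vf\rangle,\qquad
\sum\epsilon_{uv}\leq2\Delta b\tau\,\cE(f).
\]
Let $Y=\sum\Vert r_{uv}\Vert^2$. The second part of Proposition~\ref{two sites}
gives
\[
\big|\,\Vert Lf\Vert^2-\cE(f)+\E[\varphi\cdot K\varphi]-Y\big|
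\leq\tfrac12Y+C\Delta b\tau\,\cE(f).
\]
The first part, with $D_u\varphi_u=0$, gives
$\cH(f)\leq2Y+C\Delta b\tau\,\cE(f)$. Together these imply \eqref{lower}. If
$f=\sum_vf_v(x_v)$, then for every pair $u\neq v$ it lies in the sum of the ranges
of $P_u$ and $P_v$. Hence $Y=0$, and the remaining claims follow.
\end{proof}

\section{Spectral gap theorems for lower random walks}\label{sec main}

By \eqref{gap} and \eqref{lower}, it remains to bound
$\E[\varphi\cdot K\varphi]$, and we may spend $\frac14\cH(f)$ in doing so. For the
Potts model, self-consistency at distance one is enough, and the argument works
in every link. For general systems we propagate self-consistency to a large
bounded distance.

\subsection{Spectral Gap Theorem for the antiferromagnetic Potts model}

Fix any pinning. From now on, sums over sites and the relation $\sim$ refer to
unpinned sites. Put
\[
b=\log(1/\beta),\qquad\kappa=b\Delta/q,
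\]
so that $J_{uv}=-bI$ on edges. Assume for now that $b\leq1$ and $\kappa\leq1$.
Define the actual and the expected field of the color $c$ at $v$ by
\[
s_v^c=b\sum_{w\sim v}\one[x_w=c],\qquad \bar s_v^c=b\sum_{w\sim v}\pi_w^c .
\]
Since $L\one[x_w=c]=\one[x_w=c]-\pi_w^c$, they are related by
\begin{equation}\label{defect}
Ls_v^c=s_v^c-\bar s_v^c .
\end{equation}

Let $N^c$ count all neighbors of $v$ of color $c$, pinned or not. Then
$\pi_v^c=e^{-bN^c}/\sum_ae^{-bN^a}$. Since $\sum_aN^a\leq\Delta$, convexity shows
that the denominator is at least $qe^{-\kappa}$. Also $bN^c\geq s_v^c$. Thus
$\pi_v^c\leq e^{\kappa-s_v^c}/q$. Using $se^{-s}\leq1/e$, we get pointwise
\begin{equation}\label{pointwise}
\pi_v^c\leq\frac eq,\qquad \bar s_v^c\leq e,\qquad
\pi_v^c\,s_v^c\leq\frac{e^{\kappa-1}}q .
\end{equation}
In particular the system is $(b,\tau)$-weak with $\tau=eb/q\leq b$, and
$\Delta b\tau\leq eb$.

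We will need the last bound in \eqref{pointwise} with $\bar s$ in place of $s$.
That bound fails pointwise. The next lemma shows that it nearly holds when
averaged against any weight of moderate energy.

\begin{lemma}\label{potts lemma}
For every cochain $\psi$, every site $v$ and every color $c$,
\[
q\,\E\big[\psi^2\,\pi_v^c\,\bar s_v^c\big]\leq
(e^{\kappa-1}+Cb)\Vert\psi\Vert^2+C\sqrt b\,\Vert\psi\Vert\sqrt{\cE(\psi)} .
\]
\end{lemma}

\begin{proof}
Write $\pi,s,\bar s$ for $\pi_v^c,s_v^c,\bar s_v^c$. By \eqref{defect} and
\eqref{pointwise},
\[
\E[\psi^2\pi\bar s]=\E[\psi^2\pi s]-\langle\psi^2\pi,Ls\rangle
\leq\frac{e^{\kappa-1}}q\Vert\psi\Vert^2+|\langle\psi^2\pi,Ls\rangle| .
\]
Let $I_w=\big|\one[x_w=c]-\one[x'_w=c]\big|$. By \eqref{parts},
\[
|\langle\psi^2\pi,Ls\rangle|\leq
\frac b2\sum_{w\sim v}\E_w\big[\,|\psi^2\pi-\psi'^2\pi'|\,I_w\big].
\]
Changing one spin changes $\pi$ by a factor between $e^{-2b}$ and $e^{2b}$. Hence
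$|\pi-\pi'|\leq Cb\min(\pi,\pi')$, and
\begin{align*}
|\psi^2\pi-\psi'^2\pi'|
&\leq\min(\pi,\pi')\,|\psi^2-\psi'^2|+|\pi-\pi'|\,(\psi^2+\psi'^2)\\
&\leq|\psi-\psi'|\,\big(\pi|\psi|+\pi'|\psi'|\big)
+Cb\,\big(\pi\psi^2+\pi'\psi'^2\big).
\end{align*}
Exchangeability now gives
\begin{equation}\label{two terms}
|\langle\psi^2\pi,Ls\rangle|\leq
b\sum_{w\sim v}\E_w\big[\,|\psi-\psi'|\,\pi|\psi|\,I_w\big]
+Cb^2\sum_{w\sim v}\E_w\big[\pi\psi^2I_w\big].
\end{equation}
We have $\E_w[I_w\mid x]\leq\one[x_w=c]+\pi_w^c$. Therefore, by
\eqref{pointwise},
\[
\pi\sum_{w\sim v}\E_w[I_w\mid x]\leq\frac{\pi(s+\bar s)}b\leq\frac C{bq}.
\]
So the second term of \eqref{two terms} is at most $Cb\Vert\psi\Vert^2/q$. By
Cauchy--Schwarz and $\pi\leq e/q$, the first term is at most
\[
b\Big(\sum_w\E_w(\psi-\psi')^2\Big)^{1/2}
\Big(\sum_{w\sim v}\E_w[\pi^2\psi^2I_w]\Big)^{1/2}
\leq b\sqrt{2\cE(\psi)}\cdot\frac{C\Vert\psi\Vert}{q\sqrt b}.\qedhere
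\]
\end{proof}

\begin{theorem}[Spectral Gap Theorem for the Potts model]\label{potts}
There is an absolute constant $C_0$ with the following property. Let $q\geq3$ and
$0<\beta<1$, and let $G$ have maximum degree at most $\Delta$. Under every pinning
that leaves at least one site free, the antiferromagnetic Potts model satisfies
\[
\gamma\geq\frac12\left(1-\frac{(1-\beta)\Delta}q\right)-C_0(1-\beta).
\]
\end{theorem}

\begin{proof}
Put $\theta=1-\beta$ and $\kappa_0=\theta\Delta/q$. We will take $C_0\geq1$, so
the claim is trivial unless $\theta\leq\frac12$ and $\kappa_0\leq1-\theta$. In
that case $b\leq\theta(1+\theta)\leq1$ and $\kappa\leq\kappa_0+\theta\leq1$, so
the estimates above apply.

Let $f$ be a nonconstant cochain with gradient $\varphi$, and abbreviate
$\cE=\cE(f)$, $\cH=\cH(f)$. By Cauchy--Schwarz over the neighbors of $v$,
\[
\big((K\varphi)_v^c\big)^2
=\pi_v^c\Big(b\sum_{u\sim v}\sqrt{\pi_u^c}\,\varphi_u^c\Big)^2
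\leq\pi_v^c\,\bar s_v^c\cdot b\sum_{u\sim v}(\varphi_u^c)^2 .
\]
Take expectations and apply Lemma~\ref{potts lemma} with $\psi=\varphi_u^c$. Then
sum over $u$, $c$ and the at most $\Delta$ neighbors $v$ of $u$. Since
$b\Delta/q=\kappa\leq1$,
\begin{align*}
\Vert K\varphi\Vert^2
&\leq\kappa\sum_{u,c}\Big((1+Cb)\Vert\varphi_u^c\Vert^2
+C\sqrt b\,\Vert\varphi_u^c\Vert\sqrt{\cE(\varphi_u^c)}\Big)\\
&\leq(\kappa+Cb)\,\cE+C\sqrt{b\,\cE\,\cH}
\;\leq\;(\kappa+Cb)\,\cE+\tfrac12\cH .
\end{align*}
It follows that
\[
\E[\varphi\cdot K\varphi]\leq\tfrac12\Vert\varphi\Vert^2
+\tfrac12\Vert K\varphi\Vert^2
\leq\Big(\frac{1+\kappa}2+Cb\Big)\cE+\tfrac14\cH .
\]
Insert this in \eqref{lower} and recall that $\Delta b\tau\leq eb$. The terms
with $\cH$ cancel, and we obtain
\[
\Vert Lf\Vert^2\geq\Big(\frac{1-\kappa}2-Cb\Big)\cE .
\]
As $\kappa\leq\kappa_0+\theta$ and $b\leq2\theta$, the theorem follows from
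\eqref{gap}.
\end{proof}

To pass from the gap to optimal mixing we use a theorem of Chen, Liu and Vigoda
\cite{CLV}. Consider a spin system of maximum degree $\Delta$ whose conditional
marginals are all at least $p_0>0$. Suppose that, in every link with $m\geq2$
free sites, the walk on the one-skeleton has second eigenvalue at most
$\eta/(m-1)$. Then the lower walk mixes in $O_{\Delta,p_0,\eta}(n\log n)$ steps.

\begin{corollary}\label{potts cor}
Let $\varepsilon>0$, $\Delta\geq4C_0q^2/\varepsilon$ and
$q\geq(1-\beta)\Delta+\varepsilon$. On graphs of maximum degree at most $\Delta$,
the following hold.
\begin{enumerate}
\item Under every pinning, $\gamma\geq\varepsilon/(4q)$, and the walk mixes in
$O(q^2n^2/\varepsilon)$ steps.
\item The complex $X$ has one-sided local spectral expansion: every link with
$m\geq2$ free sites has second eigenvalue at most $4q/(\varepsilon(m-1))$.
\item For fixed $q,\beta,\Delta$, the walk mixes in $O(n\log n)$ steps and $Z$
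has an FPRAS.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $1-\beta\leq q/\Delta$, Theorem~\ref{potts} gives
$\gamma\geq\varepsilon/(2q)-C_0q/\Delta\geq\varepsilon/(4q)$. We are in the
nontrivial case of that theorem, so $b\Delta\leq q$. Every conditional marginal
is therefore at least $e^{-q}/q$, and $\log(1/\min\mu)\leq2qn$. This proves the
first item.

The second item is the argument of \cite{AJKPV}. A function on the vertices of a
link is a family $(f_v)$ of functions of one spin. It is orthogonal to the
constants when $\sum_v\E f_v(x_v)=0$. In that case
\[
\sum_{u\neq v}\E[f_uf_v]\leq\Var\Big(\sum_vf_v\Big)
\leq\frac1\gamma\sum_v\Vert D_vf_v\Vert^2
\leq\frac{4q}\varepsilon\sum_v\E f_v^2 .
\]
The Rayleigh quotient of $(f_v)$ for the walk on the one-skeleton is the left
side divided by $(m-1)\sum_v\E f_v^2$.

The mixing time in the third item now follows from \cite{CLV}. The FPRAS follows
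from the first item by the standard reduction from counting to sampling under
pinnings \cite{JVV}.
\end{proof}

Taking $\varepsilon=4C_0q^2/\Delta$ gives Theorem~\ref{intro potts}.

\subsection{Spectral Gap Theorem for general spin systems}\label{sec general}

We now consider the system \eqref{scaled}. In this subsection constants may depend
on $q,h,J$ and on the parameter $t$ below. The notation $o(1)$ refers to
$\Delta\to\infty$ and is uniform in the graph.

\begin{definition}\label{unique def}
Let $0\leq t\leq1$, and let $\Phi$ be as in \eqref{recursion}. Let $S_0$ be the
simplex of probability vectors in $\R^q$, and let
\[
S_{k+1}=\conv\{\Phi(t'p):p\in S_k,\ t\leq t'\leq1\}.
\]
These are nested compact convex sets. The pair $(h,J)$ is \emph{$t$-unique} if
their intersection is a single point $p_*$. The \emph{uniqueness region} is the
set of $1$-unique pairs.
\end{definition}

For $t=1$, the set $S_k$ is the convex hull of the root marginals that the
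limiting recursion can produce from boundary conditions at depth $k$. Smaller
values of $t$ allow degrees between $t\Delta$ and $\Delta$.

For a probability vector $p$ put
$W_p=\diag(\sqrt p)\,(I-\sqrt p\sqrt p^{\,T})$, and define
\[
R=W_{p_*}^TJW_{p_*}.
\]
We have $\Phi(p_*)=p_*$ and
$\Phi'(p_*)=(\diag(p_*)-p_*p_*^T)J=W_{p_*}W_{p_*}^TJ$. So the symmetric matrix $R$
has the same nonzero eigenvalues as $\Phi'(p_*)$.

Let $\mathbf e_1,\dots,\mathbf e_q$ be the standard basis of $\R^q$, and set
\[
m_v=\frac1\Delta\sum_{w\sim v}\mathbf e_{x_w},\qquad
y_v=Lm_v=m_v-\frac1\Delta\sum_{w\sim v}\pi_w .
\]
Then $\pi_v=\Phi(m_v)$. The vector $y_v$ measures the failure of self-consistency
at $v$. For a cochain $\psi$, write
$\Vert\psi\Vert_*^2=\Vert\psi\Vert^2+\cE(\psi)$.

\begin{lemma}\label{hardy}
For every cochain $\psi$ and every site $v$, we have
$\Vert\psi\,y_v\Vert\leq C\Delta^{-1/2}\Vert\psi\Vert_*$.
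\end{lemma}

\begin{proof}
Let $m$ and $y$ be corresponding coordinates of $m_v$ and $y_v$. Changing one spin
changes $m$ by at most $1/\Delta$, and each $\pi_z$ by at most $C/\Delta$. Hence it
changes $y$ by at most $C/\Delta$. We use \eqref{parts} together with the identity
\[
\psi^2y-\psi'^2y'=(\psi-\psi')(\psi y+\psi'y')+\psi\psi'(y-y').
\]
As $m$ depends only on the neighbors of $v$, this gives
\begin{align*}
\Vert\psi y\Vert^2=\langle\psi^2y,Lm\rangle
&\leq\frac1{2\Delta}\sum_{w\sim v}
\Big(2\sqrt2\,\Vert D_w\psi\Vert\,\Vert\psi y\Vert
+\frac C\Delta\Vert\psi\Vert^2\Big)\\
&\leq\Vert\psi y\Vert\sqrt{\frac{2\cE(\psi)}\Delta}+\frac C\Delta\Vert\psi\Vert^2 .
\end{align*}
Thus $\Vert\psi y\Vert^2\leq C\Vert\psi\Vert_*^2/\Delta$. Sum over the $q$
coordinates.
\end{proof}

\begin{lemma}\label{fixed point}
Let $(h,J)$ be $t$-unique. There is $\delta=\delta(\Delta)=o(1)$ such that, on
every graph with all degrees in $[t\Delta,\Delta]$, for every cochain $\psi$ and
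every site $v$,
\[
\Vert\psi\,(\pi_v-p_*)\Vert\leq\delta\,\Vert\psi\Vert_* .
\]
\end{lemma}

\begin{proof}
Let $d_v^k(x)$ be the distance from $\pi_v(x)$ to $S_k$, so that $d_v^0=0$. For
$w\sim v$, let $p_w$ be the point of $S_k$ nearest to $\pi_w$. By convexity,
$\frac1\Delta\sum_{w\sim v}p_w=t'p$ with $p\in S_k$ and $t'=\deg(v)/\Delta$. So
$\Phi(t'p)\in S_{k+1}$. As $\pi_v=\Phi(m_v)$ and $\Phi$ is Lipschitz,
\[
d_v^{k+1}\leq C\,|m_v-t'p|\leq C\Big(|y_v|+\frac1\Delta\sum_{w\sim v}d_w^k\Big).
\]
Multiply by $|\psi|$ and take norms. By Lemma~\ref{hardy} and induction on $k$,
\[
\max_v\Vert\psi\,d_v^k\Vert\leq C_k\Delta^{-1/2}\Vert\psi\Vert_*,
\]
where $C_k$ does not depend on $\Delta$, on the graph or on $\psi$. Finally,
$|\pi_v-p_*|\leq d_v^k+\operatorname{diam}S_k$. We may therefore take
$\delta=\inf_k(C_k\Delta^{-1/2}+\operatorname{diam}S_k)$. This tends to $0$,
because $\operatorname{diam}S_k\to0$.
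\end{proof}

\begin{theorem}[Spectral Gap Theorem for general spin systems]\label{general}
Let $(h,J)$ be $t$-unique. Let $G$ be a graph with adjacency matrix $A$ and all
degrees in $[t\Delta,\Delta]$. Then the system \eqref{scaled} satisfies
\[
\gamma=1-\lambda_{\max}\big(\tfrac1\Delta A\otimes R\big)+o(1).
\]
In particular, $\gamma\geq1-\Vert R\Vert-o(1)$.
\end{theorem}

\begin{proof}
For large $\Delta$ the system is $(b,b)$-weak with $b=C/\Delta$, so
$\Delta b\tau=o(1)$. Put $K_*=\frac1\Delta A\otimes R$ and
$\lambda=\lambda_{\max}(K_*)$.

Let $f$ be a cochain with gradient $\varphi$. Since $\varphi_u$ is orthogonal to
$\sqrt{\pi_u}$, for $u\sim v$ we have
\[
\varphi_u\cdot K_{uv}\varphi_v
=\tfrac1\Delta\,\varphi_u\cdot W_{\pi_u}^TJW_{\pi_v}\varphi_v .
\]
The entries of $p_*$ and of all $\pi_v$ are bounded below by a positive constant,
and $p\mapsto W_p$ is Lipschitz on such vectors. Apply Lemma~\ref{fixed point} to
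each coordinate of $\varphi_u$, and then Cauchy--Schwarz. This gives
\begin{align}
\big|\E[\varphi\cdot(K-K_*)\varphi]\big|
&\leq\frac C\Delta\sum_u\sum_{v\sim u}
\E\Big[|\varphi_u|\big(|\pi_u-p_*|+|\pi_v-p_*|\big)|\varphi_v|\Big]\notag\\
&\leq\frac{C\delta}\Delta\sum_u\sum_{v\sim u}
\Big(\sum_a\Vert\varphi_u^a\Vert_*^2\Big)^{1/2}\Vert\varphi_v\Vert
\;\leq\;C\delta\,\big(\cE(f)+\cH(f)\big).\label{replace}
\end{align}
For large $\Delta$, the last coefficient $C\delta$ is at most $\frac14$. Also
$\E[\varphi\cdot K_*\varphi]\leq\lambda\,\cE(f)$. So \eqref{lower} yields
$\Vert Lf\Vert^2\geq(1-\lambda-o(1))\,\cE(f)$, and $\gamma\geq1-\lambda-o(1)$.

For the reverse inequality, note that $R\sqrt{p_*}=0$. The restriction of $K_*$ to
$\R^V\otimes(\sqrt{p_*})^\perp$ has trace zero, so its largest eigenvalue is
nonnegative and equals $\lambda$. Choose a corresponding eigenvector
$z\otimes\xi$, with $|z|=|\xi|=1$ and $\xi\cdot\sqrt{p_*}=0$. Let
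$F(a)=\xi_a/\sqrt{p_*(a)}$ and $f(x)=\sum_vz_vF(x_v)$. Then
\[
\varphi_v^a=z_v\sqrt{\pi_v^a}\,\big(F(a)-\pi_v\cdot F\big),
\qquad\text{so}\qquad
|\varphi_v-z_v\xi|\leq C|z_v|\,|\pi_v-p_*| .
\]
Lemma~\ref{fixed point} with $\psi=1$ gives
$\Vert\varphi-z\otimes\xi\Vert=o(1)$. Hence $\cE(f)=1+o(1)$ and
$\E[\varphi\cdot K_*\varphi]=\lambda+o(1)$. By Proposition~\ref{localization},
$\cH(f)=o(1)$. Now \eqref{upper} and \eqref{replace} give
$\Vert Lf\Vert^2\leq1-\lambda+o(1)$, and \eqref{gap} completes the proof.
\end{proof}

\begin{corollary}[Uniqueness implies rapid mixing]\label{interior}
Let $(h,J)$ be an interior point of the uniqueness region. There are $c>0$ and
$\Delta_0$ such that $\gamma\geq c$ on every $\Delta$-regular graph with
$\Delta\geq\Delta_0$. On these graphs the walk mixes in $O(n^2)$ steps, uniformly
in $\Delta$.
\end{corollary}

\begin{proof}
We have $\log(1/\min\mu)=O(n)$, so by Theorem~\ref{general} it suffices to show
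that $\Vert R\Vert<1$. For small $\varepsilon>0$, the pair
$(h-\varepsilon Jp_*,(1+\varepsilon)J)$ is $1$-unique. Its map $\Phi_\varepsilon$
also fixes $p_*$. Hence the iterates of $\Phi_\varepsilon$ converge to $p_*$
uniformly on the simplex. By continuity, $p_*$ is then a Lyapunov stable fixed
point, and it lies in the relative interior of the simplex.

A smooth map has no eigenvalue of modulus greater than $1$ at a stable fixed
point. The derivative $\Phi_\varepsilon'(p_*)=(1+\varepsilon)\Phi'(p_*)$ has its
range in the tangent space of the simplex, so this applies to all its nonzero
eigenvalues. Therefore $(1+\varepsilon)\Vert R\Vert\leq1$.
\end{proof}

\begin{corollary}[The ferromagnetic Potts model]\label{ferro}
Let $h=0$ and $J=BI$, where $0<B<B_u(q)$ and $B_u(q)$ is given by \eqref{Bu}. Then
$B<q$, and on every graph of maximum degree at most $\Delta$,
\[
\gamma=1-\frac Bq\cdot\frac{\lambda_{\max}(A)}\Delta+o(1)\geq1-\frac Bq-o(1).
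\]
\end{corollary}

\begin{proof}
Letting $\ell\to0$ in \eqref{Bu} shows that $B_u(q)\leq q$. We claim that $(0,BI)$
is $0$-unique. Let
\[
\omega_k=\max_{p\in S_k}\max_a\frac{qp_a-1}{q-1}\geq0 .
\]
Take $p\in S_k$ and $0\leq t'\leq1$. Convexity of the exponential, applied to the
coordinates other than $a$, gives
\[
\Phi(t'p)_a\leq\frac1{1+(q-1)\exp\big(-t'B\,\frac{qp_a-1}{q-1}\big)}
\leq\frac1{1+(q-1)e^{-B\omega_k}} .
\]
Hence $\omega_{k+1}\leq(e^{B\omega_k}-1)/(e^{B\omega_k}+q-1)$. The sequence
$\omega_k$ is nonincreasing, and its limit $\omega$ satisfies
$\omega\leq(e^{B\omega}-1)/(e^{B\omega}+q-1)$. If $\omega>0$, then taking
$\ell=B\omega$ in \eqref{Bu} gives $B\geq B_u(q)$, a contradiction. So $\omega=0$,
and the sets $S_k$ shrink to the uniform vector.

Finally, $R$ is $B/q$ times an orthogonal projection, and the formula follows from
Theorem~\ref{general}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{two sites}}\label{appendix}

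We use the following form of Schur's test. Let $\alpha,\rho$ be probability
vectors, and let $M$ be a matrix with $\sum_a\alpha_a|M(a,c)|\leq T$ for all $c$
and $\sum_c\rho_c|M(a,c)|\leq T$ for all $a$. Then
\begin{equation}\label{schur}
\big\Vert\diag(\sqrt\alpha)\,M\,\diag(\sqrt\rho)\big\Vert\leq T .
\end{equation}
Indeed, by Cauchy--Schwarz, the bilinear form of this matrix at $(\xi,\zeta)$ is
at most
\[
\Big(\sum_{a,c}\xi_a^2\rho_c|M(a,c)|\Big)^{1/2}
\Big(\sum_{a,c}\zeta_c^2\alpha_a|M(a,c)|\Big)^{1/2}\leq T|\xi||\zeta|.
\]

\begin{proof}[Proof of Proposition \ref{two sites}]
The operators $P_u,P_v$, and hence the projection defining $r_{uv}$, act
separately for each assignment to $V\setminus\{u,v\}$. It is therefore enough to
prove both claims conditionally on such an assignment, and then average. Write
$J=J_{uv}$, $r=r_{uv}$ and $N^2=\Vert D_uf\Vert^2+\Vert D_vf\Vert^2$.

\medskip\noindent\emph{The link.}
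The law of $(x_u,x_v)$ has the form $\alpha_a\rho_ce^{J(a,c)}/z$, for probability
vectors $\alpha$ and $\rho$. Thus
\[
\pi_u^a=\alpha_ae^{J(a,x_v)}/z_{x_v},\qquad z_c=\sum_a\alpha_ae^{J(a,c)},
\]
and symmetrically for $v$. The numbers $z,z_c$ lie in $[e^{-b},e^b]$. Hence
$\pi_u^a/\alpha_a$, $\pi_v^c/\rho_c$ and the density of the link with respect to
$\alpha\otimes\rho$ all lie in $[e^{-2b},e^{2b}]$. By weakness,
\eqref{schur} applies with $T=O(\tau)$ to every matrix whose entries are
$O(|J(a,c)|)$. For the same reason $z_c=1+O(\tau)$. With
$K_0=\diag(\sqrt\alpha)J\diag(\sqrt\rho)$, we obtain
\begin{equation}\label{K0}
\Vert K_0\Vert\leq C\tau,\qquad\Vert K_{uv}-K_0\Vert\leq Cb\tau .
\end{equation}

\medskip\noindent\emph{The decomposition of $f$.}
The orthogonal complement of $\ker P_u\cap\ker P_v$ consists of the sums of a
function of $x_u$ and a function of $x_v$. So
\[
f=\text{const}+F_1(x_u)+F_2(x_v)+r,\qquad\alpha\cdot F_1=\rho\cdot F_2=0 .
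\]
Put $\xi_a=\sqrt{\alpha_a}F_1(a)$ and $\zeta_c=\sqrt{\rho_c}F_2(c)$. We have
$D_uf=D_uF_1+r$ and $D_vf=D_vF_2+r$, and $r$ is orthogonal to both $D_uF_1$ and
$D_vF_2$. Moreover,
\[
\Vert D_uF_1\Vert^2=\E\Var_{\pi_u}(F_1)\geq e^{-2}\Var_\alpha(F_1)=e^{-2}|\xi|^2.
\]
Therefore $|\xi|\leq eN$, and likewise $|\zeta|\leq eN$. Since
$\alpha\cdot F_1=0$,
\[
P_uF_1=\frac1{z_{x_v}}\sum_a\alpha_a\big(e^{J(a,x_v)}-1\big)F_1(a).
\]
By \eqref{schur} and symmetry,
\begin{equation}\label{small}
\Vert P_uF_1\Vert\leq C\tau N,\qquad\Vert P_vF_2\Vert\leq C\tau N .
\end{equation}

\medskip\noindent\emph{The first claim.}
By the definition of the gradient,
\[
\varphi_u^a-\xi_a=\sqrt{\pi_u^a}\;r(a,x_v)
+\Big(\sqrt{\pi_u^a/\alpha_a}-1\Big)\xi_a-\sqrt{\pi_u^a}\;P_uF_1 .
\]
View the three terms as vector-valued functions. The first has squared norm
$\Vert r\Vert^2$. The third has squared norm at most $C\tau^2N^2$, by
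\eqref{small}. In the second, the bracket is $O(|J(a,x_v)|+\tau)$, and weakness
gives $\E J(a,x_v)^2\leq b\,\E|J(a,x_v)|\leq b\tau$. As $\tau\leq b$, we conclude
that
\begin{equation}\label{close}
\Vert\varphi_u-\xi\Vert^2\leq2\Vert r\Vert^2+Cb\tau N^2 .
\end{equation}
The same bound holds for $\varphi_v-\zeta$. The first claim for $u\sim v$ follows,
because $\Vert D_v\varphi_u\Vert=\Vert D_v(\varphi_u-\xi)\Vert
\leq\Vert\varphi_u-\xi\Vert$.

\medskip\noindent\emph{The second claim.}
Using $P_vF_1=F_1$ and $P_uF_2=F_2$, we find
\[
\langle D_uf,D_vf\rangle
=\Vert r\Vert^2-\langle F_1,F_2\rangle+\langle P_uF_1,P_vF_2\rangle .
\]
Here
\[
\langle F_1,F_2\rangle
=\sum_{a,c}\alpha_a\rho_cF_1(a)F_2(c)\,\frac{e^{J(a,c)}-1}z,
\qquad\frac{e^{J(a,c)}-1}z=J(a,c)\,(1+O(b)).
\]
So \eqref{schur} and \eqref{small} give
\begin{equation}\label{cross}
\langle D_uf,D_vf\rangle=\Vert r\Vert^2-\xi\cdot K_0\zeta+O(b\tau N^2).
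\end{equation}
On the other hand, $\Vert\varphi_u\Vert,\Vert\varphi_v\Vert\leq N$ by
\eqref{gradient facts}. By \eqref{K0} and \eqref{close},
\begin{align*}
\big|\E[\varphi_u\cdot K_{uv}\varphi_v]-\xi\cdot K_0\zeta\big|
&\leq Cb\tau N^2+C\tau N\big(\Vert\varphi_u-\xi\Vert
+\Vert\varphi_v-\zeta\Vert\big)\\
&\leq Cb\tau N^2+C\tau N\big(\Vert r\Vert+\sqrt{b\tau}\,N\big)\\
&\leq\tfrac12\Vert r\Vert^2+Cb\tau N^2,
\end{align*}
where the last step uses $\tau\leq b$. Together with \eqref{cross}, this proves
the second claim for $u\sim v$.

\medskip\noindent\emph{Nonadjacent sites.}
If $u\not\sim v$, then $J=0$, $K_{uv}=0$ and $\pi_u=\alpha$. Also
$P_uF_1=P_vF_2=0$ and $\langle F_1,F_2\rangle=0$. The identities above reduce to
$\Vert\varphi_u-\xi\Vert^2=\Vert r\Vert^2=\langle D_uf,D_vf\rangle$. Both claims
then hold with $\epsilon_{uv}=0$.
\end{proof}

\end{document}
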